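\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
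\DeclareMathOperator{\rk}{rk}
\newcommand{\sHom}{\mathscr{H}\!om}
\newcommand{\sEnd}{\mathscr{E}\!nd}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\begin{document}
\title{Perfectoid moduli of local shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scholze and Weinstein showed that Rapoport--Zink spaces become perfectoid at infinite level. We determine all pairs $(G,\mu)$, with $G$ any reductive group over $\Q_p$ and $\mu$ any cocharacter, for which the same holds for all moduli spaces of local shtukas bounded by $\mu$. The condition is that $\langle\gamma,\nu_b\rangle\leq 1$ for every root $\gamma$ and every Newton point $\nu_b$ that occurs. It holds for all minuscule $\mu$ and for many others, and it implies that the entire Beauville--Laszlo map $\Gr_{G,\leq\mu}\to\Bun_G\times\Spd E$ is representable in perfectoid spaces. The main tool is a perfectoidness criterion for spaces of solutions of polynomial equations on the relative Fargues--Fontaine curve, which allows arbitrary singularities.
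\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the range of validity of a theorem of Scholze and Weinstein. By \cite[Theorem D]{SW13}, a Rapoport--Zink space at infinite level gives rise to a perfectoid space over every perfectoid field, and its points are modifications of vector bundles on the Fargues--Fontaine curve. The description by modifications makes sense for any reductive group and any cocharacter, \cite[Lecture 23]{SW20}, but in general it only defines a diamond. We ask when these diamonds are perfectoid spaces.

Let $G$ be a connected reductive group over $\Q_p$, and let $\mu$ be a conjugacy class of cocharacters of $G_{\bar\Q_p}$, with field of definition $E$. Modifying the trivial $G$-bundle defines the Beauville--Laszlo map
\[
\mathrm{BL}_\mu\colon \Gr_{G,\leq\mu}\to \Bun_G\times\Spd E
\]
on the Schubert variety in the $B_\dR^+$-Grassmannian. For $b\in B(G)$ and a perfectoid field $K\supset\breve E$, its fibre $\M_{b,\mu,K}$ over the bundle $\sE_b$ is the moduli space of local shtukas at infinite level. With the signs fixed in \S\ref{equations}, this fibre is nonempty if and only if $b\in B(G,\mu^{-1})$. For $G=\GL_h$ and $\mu=(1^d,0^{h-d})$ it is the perfectoid space $\hat\M_{\infty,K}$ of \cite{SW13}. Write $\nu_b$ for the Newton point of $b$.

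\begin{thma} The following conditions on $(G,\mu)$ are equivalent.
\begin{enumerate}
\item[(i)] The map $\mathrm{BL}_\mu$ is representable in perfectoid spaces.
\item[(ii)] For all $b\in B(G,\mu^{-1})$, the diamond $\M_{b,\mu,\mathbb{C}_p}$ is a perfectoid space.
\item[(iii)] For all $b\in B(G,\mu^{-1})$ and all roots $\gamma$ of $G$, one has $\langle\gamma,\nu_b\rangle\leq 1$.
\end{enumerate}
Moreover, if $\langle\gamma,\nu_b\rangle>1$ for some root $\gamma$, then no nonempty open subspace of $\M_{b,\mu,\mathbb{C}_p}$ is perfectoid.
\end{thma}

There is no hypothesis on $p$, on $G$ or on $\mu$, and the singular points of the Schubert variety are included. Condition (i) concerns families of $G$-bundles over any perfectoid base, in which the Newton point may jump.

Our second result lists the pairs in question. Write $G_{\mathrm{ad}}$ as a product of groups $\Res_{F/\Q_p}H$ with $H$ absolutely simple. For such a factor, $\mu$ has a component $\mu_\tau$ for each $\tau\colon F\to\bar\Q_p$. We take it dominant, let $\theta$ be the highest root, and put
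\[
f=[F:\Q_p]\ ,\qquad k_\tau=\langle\theta,\mu_\tau\rangle\ ,\qquad k=\sum_\tau k_\tau\ .
\]
If $H$ is a non-split inner form of type $A$ or $C$, the standard representation embeds it into $\PGL_1(A)$ for a central simple $F$-algebra $A$ of some degree $n$. Let $\lambda\in(0,1)$ be the invariant of $A$, normalized so that $A$ is the endomorphism algebra of a semistable bundle of slope $\lambda$ on the curve of $F$. In type $C$ one has $\lambda=\frac12$. Let $m_+$ (resp.\ $m_-$) be the minimum over $\tau$ of the multiplicity of the largest (resp.\ smallest) of the $n$ weights of $\mu_\tau$.

\begin{thmb} The conditions of Theorem A hold if and only if every factor of $G_{\mathrm{ad}}$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $k\leq f$.
\item[(b)] $k=f+1$, the group $H$ is a non-split inner form of type $A$ or $C$, and $m_+\lambda<1$, $m_-(1-\lambda)<1$.
\end{enumerate}
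\end{thmb}

Local Shimura varieties are the special case of (a) in which all $k_\tau\leq 1$. For a split simple group over a $p$-adic field $F$, with one leg on the curve of $F$, the condition reads $\langle\theta,\mu\rangle\leq[F:\Q_p]$. Thus every Schubert variety, of every Dynkin type, gives perfectoid moduli spaces once the degree of $F$ is large enough, and this is the exact threshold. The smallest instance of (b) is the unit group of the quaternion division algebra over $\Q_p$, with $\mu=(2,0)$.

We comment on earlier work. Scholze and Weinstein embed the infinite-level space into a power of the universal cover of a $p$-divisible group, that is, into a Banach--Colmez space with slopes in $[0,1]$. Their theorem was extended to unramified data of Hodge type by Kim, \cite{Kim}, and of abelian type by Shen, \cite{Shen}. The embedding method also covers some non-minuscule fibres, for instance those for $\Res_{F/\Q_p}\GL_n$ with $k\leq f$. However, it needs a representation on which the weights of $\mu$ are close together, and this is already lacking for minuscule $\mu$ in types $E_6$ and $E_7$. For global Shimura varieties of arbitrary type, He proved perfectoidness of the completed stalks, \cite{He}, and perfectoidness for large $p$ was recently obtained by Partofard in the proper case, \cite{Par}, and by Nath in general, \cite{Nath}. All the results just cited concern minuscule $\mu$. A threshold of a similar kind, for Grassmannians of Banach--Colmez spaces, is due to Yi, \cite{Yi}.

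For non-minuscule $\mu$ the spaces at finite level are not rigid-analytic varieties, so we work directly at infinite level. Our third result says that the slopes of the ambient Banach--Colmez space do not matter, as long as those of the Zariski tangent spaces are small. Let $S$ be an affinoid perfectoid space of characteristic $p$, with relative curve $X_S$.

\begin{thmc} Let $P\colon\sE\to\sE'$ be a polynomial map between vector bundles on $X_S$, and let $M$ be the diamond over $S$ of sections $y$ of $\sE$ with $P(y)=0$. Assume that at every geometric point $y$ of $M$, the vector bundle $\ker dP_y$ has all slopes $\leq 1$. Then $M$ is a perfectoid space.
\end{thmc}

The idea of reading off the geometry of a space of sections from the slopes of its tangent bundle comes from the Jacobian criterion for cohomological smoothness of Fargues and Scholze, \cite[\S IV.4]{FS}. It was applied to Rapoport--Zink spaces by Ivanov and Weinstein, \cite{IW}, and developed into a differential theory of diamonds by Howe, \cite{Howe}. The expectation that perfectoidness is visible on tangent spaces belongs to this circle of ideas. Note that $dP_y$ need not have constant rank in Theorem C.

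The proof has two steps. Near a given point, we bring the equations into the form $\varphi(\xi)=p\xi+Q(\xi)$ with $Q$ small, and parametrize the small solutions by a perfectoid ball. For this we solve the equation in a ring of Lipschitz functions, modelled on the Witt vectors of a non-perfect ring. The point need not be defined over $S$, so auxiliary parameters are necessary, and the outcome is only that an open subset of $M\times\B^N$ is perfectoid. In the second step we cut this subset by equations that make it \'etale over $M$. This is possible because H\"older functions on a perfectoid ball involve only boundedly many $p$-th roots of the coordinates, a principle that we borrow from the work of Berger and Rozensztajn, \cite{BR}.

Theorem A treats all $b$ at once. If its conditions fail, some individual fibres can still be perfectoid. We determine when this happens for $G=\GL_n$ and $b=1$ (Proposition \ref{single}), but we do not have a classification of the individual fibres in general.

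The paper is arranged as follows. Section 2 contains two descent statements for perfectoidness and recalls the period rings. Theorem C is proved in Section 3. Section 4 gives the obstruction coming from slopes $>1$, and Section 5 contains the proofs of Theorems A and B.

\section{Preparations on diamonds and period rings}

In Sections 2 and 3 we fix an affinoid perfectoid space $S=\Spa(R,R^+)$ of characteristic $p$ and a pseudo-uniformizer $\varpi\in R$. All spaces and products are over $S$. Perfectoid $R$-algebras carry the spectral norm with $|\varpi|=p^{-1}$ at every rank one point, and $v=-\log_p|\cdot|$. The norm of a tuple, matrix or polynomial is the largest norm of an entry or coefficient. The letters $C$, $C'$ denote complete algebraically closed fields, and a $C$-point is a map from $\Spa(C,\OO_C)$. We write $\B^N$ for the perfectoid closed unit ball, with coordinates $w=(w_1,\ldots,w_N)$. A map of affinoids is {\em special \'etale} if it is a composite of rational open immersions and finite \'etale maps.

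\subsection{Full points}

We will have to treat a rank one point together with all its specializations. Let $M$ be a locally spatial diamond, separated over $S$.

\begin{defn} A {\em full point} of $M$ is a map $x\colon\Spa(C,C^+)\to M$, where $C^+$ is the integral closure of $R^++\gm_C$ in $C$. A {\em neighborhood} of $x$ is an open subspace through which $x$ factors.
\end{defn}

Here $C^+$ need not be a valuation ring. By separatedness, the image of $x$ is the closure of the underlying rank one point $x_0\in|M|$. If $M$ is partially proper over $S$, then every point of $|M|$ lies in the image of a full point. If $M$ is affinoid perfectoid, the image of $x$ is the intersection of the rational neighborhoods of $x$, so that these form a basis of neighborhoods. If in addition $C$ is the completed algebraic closure of the residue field of $x_0$, then $\Spa(C,C^+)$ is a cofiltered limit of special \'etale spaces over $M$.

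\begin{lemma}\label{etaledescent} Let $\Sigma\to M$ be an \'etale map from an affinoid perfectoid space. Any full point $x$ of $M$ that lifts to $\Sigma$ has an affinoid perfectoid neighborhood.
\end{lemma}

\begin{proof} We may assume that $M$ is spatial. Let $x'$ be a lift, and let $Z\subset M$ and $Z'\subset\Sigma$ be the images of $x$ and $x'$. The space $\Sigma\times_MZ$ is the disjoint union of the closures of the finitely many points above $x_0$, so $Z'$ is open and closed in it.

We claim that $Z'\to Z$ is finite \'etale. This can be checked on the $v$-cover $\Spa(C,C^+)\to Z$, \cite[Proposition 10.11]{ECD}. There $Z'$ becomes a finite disjoint union of open subsets of $\Spa(C,C^+)$, one for each $C$-point of $Z'$ over $x$. As $x'$ is a full point, $\OO^+(\Sigma)$ maps into the integral closure of $R^++\gm$ in the residue field of $x_0'$. Hence each of these $C$-points extends to $\Spa(C,C^+)$, and each of the open subsets is everything.

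Now $Z$ is the intersection of its quasicompact open neighborhoods. By \cite[Proposition 11.23]{ECD} there are such a neighborhood $V$ and an open $\Sigma_1\subset\Sigma$, finite \'etale of constant degree over $V$, with $\Sigma_1\times_VZ=Z'$. Let $\Sigma_2\to\Sigma_1\to V$ be a torsor under a finite group $\Gamma$ that dominates it. The preimages in $\Sigma_2$ of small rational neighborhoods of $x'$ are affinoid perfectoid, and they form a basis of neighborhoods of the $\Gamma$-stable set $\Sigma_2\times_VZ$. Choose three of them with $O_3\subset\gamma O_2$ and $O_2\subset\gamma O_1$ for all $\gamma\in\Gamma$. Then $O_3$ is rational in $O_1$, hence in $\gamma O_2\subset O_1$, hence in $\gamma O_1$. So $\bigcap_\gamma\gamma O_3$ is rational in $O_1$, and is a $\Gamma$-stable affinoid perfectoid space $\Spa(A,A^+)$. The action is free on geometric points, so $A$ is a Galois extension of the perfect complete Tate ring $A^\Gamma$. The quotient $\Spa(A^\Gamma,(A^+)^\Gamma)$ is the required neighborhood.
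\end{proof}

\subsection{Slices}\label{slices}

Assume now that there is a torsor $\tilde M\to M$ under a profinite group $K$, with $\tilde M$ affinoid perfectoid.

Let $U\to M\times\B^N$ be an \'etale map from an affinoid perfectoid space. For any map $Y\to M$ from an affinoid perfectoid space, $U\times_MY$ is \'etale over $\B^N_Y$. It is therefore the perfection of a unique adic space that is \'etale over the non-perfect ball $\Spa\OO(Y)\langle w\rangle$, \cite[Lemma 15.6]{ECD}. We call this space its {\em model}.

\begin{defn} A function on $U$ is {\em fibrewise analytic} if for all $Y$, its pullback to $U\times_MY$ is a function on the model. We denote the ring of such functions by $A(U)$.
\end{defn}

If $\Spa D$ is an open subset of the model that is special \'etale over the ball, then the functions on its perfection are $\widehat\bigoplus_aDw^a$, where $a$ runs over $(\Z[\frac1p]\cap[0,1))^N$. The condition is that the components with $a\neq0$ vanish, and this can be checked at geometric points. So it suffices to test the condition for $Y=\Spa(C,\OO_C)$, on small polydiscs around the $C$-points of $U\times_MY$. The subring $A(U)\subset\OO(U)$ is closed and contains $R$ and the $w_i$. It also contains the inverse of each of its elements that is a unit in $\OO(U)$. We say that $U$ has {\em enough analytic functions} if $A(U)^{1/p^\infty}$ is dense in $\OO(U)$.

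\begin{lemma}\label{enough} If $U$ has enough analytic functions and $U'\to U$ is special \'etale, then so does $U'$.
\end{lemma}

\begin{proof} For a rational subset, this follows from the statement on inverses. Let $U'\to U$ be finite \'etale. As $\OO(U)$ is the completed perfection of $A(U)$, one has $\OO(U')=\OO(U)\otimes_{A(U)}A'$ for a finite \'etale $A(U)$-algebra $A'$, \cite[Proposition 2.6.8, \S3.1]{KL}. The base change of $A'$ to the model of $U\times_MY$ is the model of $U'\times_MY$. Thus $A'\subset A(U')$, and $(A')^{1/p^\infty}$ is dense.
\end{proof}

\begin{prop}\label{slice} Let $\tilde x\colon\Spa(C,C^+)\to\tilde M$ be a full point, where $C$ is the completed algebraic closure of its residue field, and let $x$ be its image in $M$. Assume that for some $w_0\in\B^N(C,C^+)$, the full point $(x,w_0)$ has an affinoid perfectoid neighborhood $U\subset M\times\B^N$ with enough analytic functions. Then $x$ has an affinoid perfectoid neighborhood in $M$.
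\end{prop}

\begin{proof} The fibre $U_x=U\times_M\Spa(C,C^+)$ is open in the ball over $\Spa(C,C^+)$. So it contains a polydisc $\D=\{w=w_0+\delta z,\ |z_j|\leq1\}$, with $\delta$ a power of $\varpi$.

The space $\tilde U=U\times_M\tilde M$ is a limit of finite \'etale covers of $U$, and $U_x=\tilde U\times_{\tilde M}\Spa(C,C^+)$ is a limit of special \'etale spaces over $\tilde U$. Each of the latter descends to a finite \'etale cover of $U$. Hence we can approximate the functions $z_j\in\OO(U_x)$: there are a factorization $U_x\to U'\to U$, with $U'\to U$ special \'etale, and $f_j\in\OO(U')$ such that $|f_j-z_j|<1$ on $U_x$. By Lemma \ref{enough}, we may assume that all $f_j^q\in A(U')$ for some power $q$ of $p$. Put
\[
F_j=f_j^{pq}+\varpi w_j\in A(U')\ ,\qquad \Sigma=\{F_1=\dots=F_N=0\}\subset U'\ .
\]
Then $\Sigma$ is affinoid perfectoid.

On the model of $U'\times_M\tilde M$, which is a smooth sousperfectoid space over $\tilde M$, we have $dF_j=\varpi\,dw_j$. A map of such spaces that induces an isomorphism on differentials is \'etale, \cite[\S IV.4.1]{FS}. So $(F_1,\ldots,F_N)$ is an \'etale map from the model to $\mathbb{A}^N_{\tilde M}$, and $\Sigma\times_M\tilde M\to\tilde M$ is \'etale and separated. By \cite[Proposition 10.11]{ECD}, $\Sigma\to M$ is \'etale.

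On $\D$, the function $F_j$ is an element of $\OO_C\langle z\rangle$ congruent to $z_j^{pq}$ modulo $\gm_C$. Therefore $(F_1,\ldots,F_N)$ is a finite surjective self-map of the unit polydisc over $C$. It has a zero, which necessarily lies in $\gm_C^N$. This lifts $x$ to $\Sigma$, and we apply Lemma \ref{etaledescent}.
\end{proof}

\subsection{Period rings}\label{periods}

Our references are \cite{FF}, \cite[\S\S5, 6, 8]{KL} and \cite[Chapter II]{FS}. Fix a rational number $s$ with $s<1<ps$, and put $I=[s,ps]$, $J=[s,s]$. For $Y=\Spa(A,A^+)$ affinoid perfectoid and $r>0$, the ring $W(A^\circ)[1/p[\varpi]]$ has the norm
\[
\Big|\sum p^i[a_i]\Big|_r=\max_i\ p^{-i}|a_i|^r\ .
\]
Let $B_I(Y)$ and $B_J(Y)$ be its completions for $|\cdot|_I=\max(|\cdot|_s,|\cdot|_{ps})$ and $|\cdot|_J=|\cdot|_s$. We omit the subscript when it is clear. Finite sums are dense. Hence the norm of an element at a point is a continuous function on the Berkovich spectrum of $A$, and its maximum is the norm over $Y$.

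Restriction and $\varphi$ are maps $B_I\to B_J$ of norm $\leq1$, and
\[
H^0(X_Y,\OO(d))=\{y\in B_I(Y)\mid\varphi(y)=p^dy\ \text{in}\ B_J(Y)\}\ .
\]
The rings $B_I(C)$ and $B_J(C)$ are principal ideal domains. The element $t_0=p-[\varpi]$ defines a divisor of degree one on the curve, whose preimage in the annulus $I$ is $\{t_0=0\}$. Both $t_0$ and $\varphi(t_0)$ are units in $B_J(S)$.

Write $\BC(\sE)$ for the sheaf of sections of a vector bundle $\sE$. It is a locally spatial diamond, partially proper over $S$, \cite[Proposition II.2.16]{FS}. By \cite[Proposition II.2.2]{FS}, the map
\[
u\mapsto\ell(u)=\sum_{i\in\Z}p^{-i}[u^{p^i}]
\]
is an isomorphism from the perfectoid open unit disc, with a Lubin--Tate group law $\oplus$, onto $\BC(\OO(1))$. For $0\neq u\in\gm_C$ one has $|\ell(u)|_I=\max_ip^{i-sp^iv(u)}$. Thus $v(u)|\ell(u)|_I$ is the maximum of $rp^{-sr}$ over $r\in p^\Z v(u)$. As $v(u\ominus u')=v(u-u')$, we obtain
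\begin{equation}\label{ell}
\frac{c^{-1}}{v(u-u')}\leq|\ell(u)-\ell(u')|_I\leq\frac{c}{v(u-u')}\ .
\end{equation}
Here and below, $c\geq2$ is a sufficiently large constant that depends only on $p$ and $s$.

\begin{lemma}\label{loci} Let $Y$ be affinoid perfectoid, $z\in B_I(Y)$ and $e\geq0$. Each of the conditions $z=0$ and $z\in t_0^eB_I$ defines an affinoid perfectoid subfunctor $Y_0\subset Y$, and $\OO(Y)\to\OO(Y_0)$ has dense image.
\end{lemma}

\begin{proof} Choose finite sums $z_m=\sum p^i[a_{i,m}]$ with $|z-z_m|<p^{-m}$. The condition $|z_m|\leq p^{-m}$ consists of upper bounds on the $|a_{i,m}|$, and the locus $z=0$ is the intersection of these Weierstrass domains. Divisibility by $t_0$ is the vanishing of a function on the untilt $B_I(Y)/t_0$. This is a Zariski closed condition, also on the tilt, \cite[\S II.0.1]{FS}. On that locus we divide by $t_0$ and continue by induction.
\end{proof}

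\section{Polynomial equations on the Fargues--Fontaine curve}

\subsection{Statement of result}

A polynomial map $P\colon\sE\to\sE'$ is a finite sum of linear maps $\Sym^j\sE\to\sE'$. Let $M\subset\BC(\sE)$ be its zero locus. If $x$ is a full point of $M$, given by a section $y_x$ over $X_C$, we put $\sT_x=\ker(dP_{y_x})$. This is a vector bundle on $X_C$. Theorem C follows from a pointwise statement.

\begin{Theorem}\label{criterion} If all slopes of $\sT_x$ are $\leq1$, then $x$ has an affinoid perfectoid neighborhood in $M$.
\end{Theorem}

We make two reductions. Large twists of a vector bundle on $X_S$ are globally generated and have no $H^1$, \cite[Theorem II.2.6]{FS}. So $\sE$ is a subbundle of some $\OO(d)^n$ with $d\geq 1$. For $d'$ large, both $\OO(d)^n/\sE$ and $\sE'$ are subbundles of sums of copies of $\OO(d')$, and the resulting maps $\Sym^j\sE\to\OO(d')$ extend to $\Sym^j(\OO(d)^n)$. Without changing $M$ or $\sT_x$, we may therefore assume that
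\[
\sE=\OO(d)^n\ ,\qquad\sE'=\OO(d')^{n'}\ .
\]
Then $P$ is a tuple of polynomials over $B_I(S)$, and $M$ parametrizes the $y\in B_I^n$ with $\varphi(y)=p^dy$ and $P(y)=0$.

Next, the sections $\ell(\varpi)$ and $\ell(\varpi^{p+1})$ of $\OO(1)$ have no common zero. Indeed, they are nowhere $\Q_p$-proportional, as $\Q_p^\times$ changes $v(u)$ only by powers of $p$. Their monomials of degree $d-1$ give an exact sequence
\[
0\to\OO^{d-1}\to\OO(1)^d\to\OO(d)\to0\ .
\]
Thus $\BC(\sE)$ is the quotient of an open polydisc by $\Q_p^{(d-1)n}$. A closed polydisc around $0$ is an open subgroup, and it meets the kernel in a compact open subgroup $K$. Choose it so large that its interior contains a lift of $x$, and let $\tilde M$ be the preimage of $M$ in it. By Lemma \ref{loci}, $\tilde M$ is affinoid perfectoid, and $M_0=\tilde M/K$ is a neighborhood of $x$ to which \S\ref{slices} applies. Neither the hypothesis nor the conclusion of the theorem depends on the size of $C$. So we assume that $C$ is the completed algebraic closure of the residue field of the lift.

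\subsection{Lipschitz sections}

Let $\W\subset\B^N$ be a rational subset and $\nu\geq1$ an integer. Let $\D_\nu$ be the polydisc with coordinates $u_1,\ldots,u_n$ defined by $|u_j|\leq|\varpi^\nu|$, and let $Y=\W\times\D_\nu$. For $a\in\OO_C$, or a tuple of such, put
\[
\omega(a)=\frac1{1+v(a)}\ .
\]
Fix $\Lambda\geq1$. The {\em distance} of two $C$-points $(w,u)$, $(w',u')$ of $Y$ over the same $C$-point of $S$ is
\[
\mathrm{dist}=\max\Big(\Lambda\,\omega(w-w'),\ \frac{\nu}{v(u-u')}\Big)\ .
\]
For $a\in\OO(Y)^\circ$, let $L(a)\in[0,\infty]$ be the least constant such that $\omega(a(w,u)-a(w',u'))\leq L(a)\,\mathrm{dist}$ for all such pairs. Then $L$ vanishes on $R^\circ$, and
\[
L(a\pm a'),\ L(aa')\leq\max(L(a),L(a'))\ ,\quad L(a^{1/p})\leq pL(a)\ ,\quad L(a)\leq(1+e)L(\varpi^ea)
\]
for $e\geq0$.

A {\em monomial} is an element $\beta\in\Q_p\cdot[\varpi^e]$ with $e\in\Z[\frac1p]$. Every element $z$ of $B_I(Y)$ or $B_J(Y)$ has {\em expansions} $z=\sum_k\beta_k[a_k]$, with monomials $\beta_k\to0$ and $a_k\in\OO(Y)^\circ$, and $|z|$ is the infimum of $\sup_k|\beta_k|$ over all expansions. We define
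\[
\|z\|=\inf\ \sup_k\ |\beta_k|\max(1,L(a_k))\in[0,\infty]\ ,
\]
again taking the infimum over all expansions. By concatenating and multiplying expansions, one sees that the elements with $\|z\|<\infty$ form a nonarchimedean Banach ring. Moreover $|z|\leq\|z\|$, and restriction and $\varphi$ do not increase $\|\cdot\|$.

\begin{lemma}\label{lipschitz}
\begin{enumerate}
\item[(i)] One has $|z(w,u)-z(w',u')|\leq c\|z\|\,\mathrm{dist}$.
\item[(ii)] For $z\in B_J(Y)$ there is $\zeta\in B_I(Y)$ with $(\varphi-p)\zeta=z$ and $\|\zeta\|\leq c\|z\|$. The same holds over a field $C$, with $|\cdot|$ in place of $\|\cdot\|$.
\item[(iii)] One has $\|\ell(u_j)\|\leq c/\nu$.
\end{enumerate}
\end{lemma}

\begin{proof} (i) For $a,a'\in\OO_C$, the Witt components of $[a]-[a']$ are divisible by $a-a'$. Hence, with $r=v(a-a')$,
\[
|[a]-[a']|_I\leq\max_{k\geq0}p^{-k-sr/p^k}\leq\frac1{1+sr\log p}\leq c\,\omega(a-a')\ .
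\]

(ii) We treat each term $\beta[a]$ of an expansion separately. Let $\beta\in\Q_p\cdot[\varpi^e]$, and put
\[
\zeta=-\sum_{k\geq0}p^{-k-1}\varphi^k(\beta)[a^{p^k}]\quad(e\geq1)\ ,\qquad
\zeta=\sum_{k\geq1}p^{k-1}\varphi^{-k}(\beta)[a^{1/p^k}]\quad(e<1)\ .
\]
In the first case the $k$-th monomial has $I$-norm at most $p^{k+1-(p^k-1)s}|\beta|_s$, and $L(a^{p^k})\leq L(a)$. In the second case it has $I$-norm at most $p^{1+s-k}|\beta|_s$, because $0\leq s-r/p^k\leq s$ for $r\in I$, and $L(a^{1/p^k})\leq p^kL(a)$. In both cases $(\varphi-p)\zeta=\beta[a]$. Summing over all terms gives an expansion with the required bound.

(iii) The $i$-th term of $\ell(u_j)$ is $\beta[a]$ with $\beta=p^{-i}[\varpi^r]$ and $a=(u_j/\varpi^\nu)^{p^i}$, where $r=\nu p^i$. One has $|\beta|=rp^{-sr}/\nu$ and
\[
L(a)\leq\sup_{h\geq1}\frac{h}{1+r(h-1)}=\max(1,r^{-1})\ .
\]
Since $\max(r,1)p^{-sr}$ is bounded, the claim follows.
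\end{proof}

Call an element of $B_I(\W)$ or $B_J(\W)$ {\em tame} if it has an expansion with $a_k\in\OO(\W)^\circ$ and $|\beta_k|L(a_k)$ bounded. This notion does not depend on $\nu$ or $\Lambda$. The tame elements form rings, which are preserved by restriction and $\varphi$. They include the $[w_i]$ and the elements of $B_I(S)$ and $B_J(S)$.

\begin{lemma}\label{tame} If $z$ is tame, then $\|z\|\to|z|$ as $\Lambda\to\infty$, even if one only allows expansions over $\W$. In particular, if $g$ and $h$ are tame square matrices with $|1-gh|<1$, then $g^{-1}$ is tame.
\end{lemma}

\begin{proof} For functions on $\W$, the constant $L$ is proportional to $\Lambda^{-1}$. So for $\epsilon>0$ it is enough to find an expansion over $\W$ with $|\beta_k|L(a_k)$ bounded and all $|\beta_k|\leq|z|+2\epsilon$.

Start from an expansion with the first property, and keep its terms with $|\beta_k|\leq\epsilon$. Let $z'$ be the sum of the finitely many other terms, so that $|z'|\leq|z|+\epsilon$. For $L_0<\infty$, the functions with $L\leq L_0$ form a subring $A_0\subset\OO(\W)^\circ$. If $L_0$ is large, then $z'\in\beta W(A_0)$ for a monomial $\beta$. Thus
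\[
z'=\sum_{k\geq0}\beta p^k[a'_k]\ ,\qquad L(a'_k)\leq p^kL_0\ .
\]
This expansion has the first property, and $|\beta p^k|\leq\epsilon$ for almost all $k$. It is the Teichm\"uller expansion of $z'$, up to a scalar, so each term has norm at most $|z'|$. In each of the finitely many remaining terms, move a power of $\varpi$ from $a'_k$ into the monomial, so that the monomial gets norm at most $|z'|+\epsilon$. This keeps $L$ finite.

The last assertion follows by summing a geometric series.
\end{proof}

\subsection{A normal form}

We return to the situation of Theorem \ref{criterion}. The cokernel of $dP_{y_x}$ has torsion at finitely many points of $X_C$. We choose $s$ so that the circle $J$ contains no point above them. This fixes $c$, and we put $\kappa=c^{-5}$.

\begin{prop}\label{normalform} There exist $\nu$, $\Lambda$, a rational subset $\W\subset\B^N$, a point $w_0\in\W(C,C^+)$, a tame vector $y_0\in B_I(\W)^n$, a tame matrix
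\[
\rho=g_1\,\mathrm{diag}(t_0^{e_1},\ldots,t_0^{e_n})\,g_2\ ,\qquad g_i\in\GL_n(B_I(\W))\ ,\quad e_i\geq 0\ ,
\]
and a polynomial map $Q\colon B_J^n\to B_J^n$ over $\W$ with the following properties.
\begin{enumerate}
\item[(i)] The homogeneous parts of $Q$ satisfy $\|Q_j\|(c/\nu)^{j-1}\leq\kappa$ for all $j\geq0$.
\item[(ii)] Over any affinoid perfectoid space over $\W$, a vector $y\in B_I^n$ with $P(y)=0$ satisfies $\varphi(y)=p^dy$ if and only if $\xi=\rho(y-y_0)$ satisfies
\begin{equation}\label{main}
\varphi(\xi)=p\xi+Q(\xi)\ .
\end{equation}
\item[(iii)] At the point $(y_x,w_0)$, one has $|\xi|<c^{-2}/\nu$.
\end{enumerate}
\end{prop}

\begin{proof} Given $y_0$, $\rho$ and an $n\times n'$ matrix $\Theta$ over $B_J$, define
\[
Q(\xi)=\varphi(\rho)\big(p^dy-\varphi(y_0)\big)-\Theta P(y)-p\xi\ ,\qquad y=y_0+\rho^{-1}\xi\ .
\]
Since $\rho$ and $\varphi(\rho)$ are invertible over $B_J$, this makes sense and (ii) holds.

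We first make the choices over $C$, where we take $y_0=y_x$. Let $\sT=\sT_x$, of rank $r$. The bundle $\sT^\vee(1)$ is a sum of bundles $\OO(e/h)$ with $e\geq0$. Each of these is the direct image from $X_C\otimes\Q_{p^h}$ of the line bundle of an effective divisor, which we can take to be supported above $t_0=0$. So it receives a map from $\OO^h$ which is an isomorphism away from $t_0=0$. Dually, there is a map $\sT\to\OO(1)^r$ which is an isomorphism away from $t_0=0$.

The module $\sT_I\subset B_I(C)^n$ is saturated, hence a direct summand. Extend $\sT_I\to B_I(C)^r$ to a matrix $\rho$ by an isomorphism of a complement with $B_I(C)^{n-r}$. By the theory of elementary divisors, $\rho$ has the stated form. As $\sT\to\OO(1)^r$ is compatible with the gluing, $p^d\varphi(\rho)-p\rho$ vanishes on $\sT_J$. The cokernel of $dP_{y_x}$ over $B_J(C)$ is free by the choice of $s$, so we can write
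\[
p^d\varphi(\rho)-p\rho=\Theta\,dP_{y_x}\ .
\]
For these choices, $Q_0=0$, $Q_1=0$ and $\xi=0$. Choose $\nu$ so large that
\begin{equation}\label{strict}
|Q_j|(c/\nu)^{j-1}<\kappa\qquad(j\geq0)\ .
\end{equation}

Now approximate the entries of $y_0$, $g_i$, $h_i=g_i^{-1}$ and $\Theta$ by finite sums $\sum\beta_l[w_{0,l}]$, with monomials $\beta_l$ and $w_{0,l}\in\gm_C$. We do this so closely that \eqref{strict}, (iii) and $|1-g_ih_i|<1$ still hold. Replace the $w_{0,l}$ by the coordinates $w_l$ of a ball $\B^N$. By continuity, $|1-g_ih_i|<1$ and \eqref{strict} hold over a rational neighborhood $\W$ of the full point $w_0$. By Lemma \ref{tame}, the coefficients of $Q$ are tame, and (i) holds for large $\Lambda$.
\end{proof}

\subsection{Solving the equation}

Write $\ell(u)$ for the vector $(\ell(u_j))_j$.

\begin{prop}\label{solve} Equation \eqref{main} has a solution $\sigma\in B_I(Y)^n$ with $\|\sigma\|\leq c/\nu$, such that the following hold for every $C'$-point $w$ of $\W$.
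\begin{enumerate}
\item[(i)] For $u,u'\in\D_\nu(C')$, one has $|\sigma(w,u)-\sigma(w,u')|=|\ell(u)-\ell(u')|$.
\item[(ii)] Every solution $\xi\in B_I(C')^n$ with $|\xi|\leq c^{-2}/\nu$ equals $\sigma(w,u)$ for a unique $u$, and $v(u)>\nu$.
\end{enumerate}
\end{prop}

\begin{proof} On the ball $\|\xi\|\leq c/\nu$, the map $Q$ is $\kappa$-Lipschitz and bounded by $c\kappa/\nu$. The same is true for $|\cdot|$ at each point of $\W$. Start with $\xi_0=\ell(u)$. Let $E_k=Q(\xi_k)-(\varphi-p)\xi_k$, solve $(\varphi-p)\zeta_k=E_k$ by Lemma \ref{lipschitz} (ii), and put $\xi_{k+1}=\xi_k+\zeta_k$. Then $\|E_0\|\leq c\kappa/\nu$ and $\|E_{k+1}\|\leq c\kappa\|E_k\|$. So the $\xi_k$ converge to a solution $\sigma$ with
\[
\|\sigma-\ell(u)\|\leq c^{-3}/\nu\ .
\]
By Lemma \ref{lipschitz} (i) and \eqref{ell},
\begin{equation}\label{almostlinear}
\big|\sigma(w,u)-\sigma(w,u')-\ell(u\ominus u')\big|\leq c^{-1}|\ell(u\ominus u')|\ .
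\end{equation}
This proves (i), and the uniqueness in (ii).

For existence, put $u^{(0)}=0$ and $\delta_k=|\xi-\sigma(w,u^{(k)})|$, so that $\delta_0\leq c^{-2}/\nu$. As both $\xi$ and $\sigma(w,u^{(k)})$ solve \eqref{main}, applying $\varphi-p$ to their difference gives an element of norm at most $\kappa\delta_k$. By Lemma \ref{lipschitz} (ii), the difference lies within $c\kappa\delta_k$ of an element $\ell(e_k)$ of the kernel of $\varphi-p$. Then $|\ell(e_k)|\leq\delta_k$, so $v(e_k)\geq1/(c\delta_k)\geq c\nu$. Put $u^{(k+1)}=u^{(k)}\oplus e_k$. By \eqref{almostlinear}, $\delta_{k+1}\leq\delta_k/c$. Hence the $u^{(k)}$ converge to the desired point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}] Let $Y_0\subset Y$ be the locus where $\sigma\in\rho B_I^n$ and where $y=y_0+\rho^{-1}\sigma$ satisfies $P(y)=0$. By Lemma \ref{loci} it is affinoid perfectoid, and $\OO(Y)\to\OO(Y_0)$ has dense image. We get a quasicompact and quasiseparated map
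\[
Y_0\to M\times\W\ ,\qquad(w,u)\mapsto(y,w)\ .
\]
Let $\Omega\subset M\times\W$ be the open set of points whose rank one generalization satisfies $|\rho(y-y_0)|<c^{-2}/\nu$. It is a neighborhood of $(x,w_0)$. By Proposition \ref{solve} (ii), our map is bijective over $\Omega$ on geometric points. This includes those of higher rank, because $v(u)>\nu$ is a strict inequality. So the map is an isomorphism over $\Omega$, \cite[Lemma 12.5]{ECD}. Choose a rational subset $U\subset Y_0$ which is a neighborhood of $(x,w_0)$ inside $\Omega\cap(M_0\times\W)$.

By Proposition \ref{slice}, it remains to show that $U$ has enough analytic functions. The closure of $A(U)^{1/p^\infty}$ is a perfect subring of $\OO(U)$ which contains $R$ and the $w_i$ and is stable under inverting units. So it is enough to show that $u_j^q\in A(U)$ for some power $q$ of $p$.

Let $(y,w)$ and $(y,w')$ be two $C'$-points of $U$ in the same fibre over $M$, with coordinates $u$ and $u'$. By \eqref{ell} and Proposition \ref{solve} (i),
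\[
\frac{c^{-1}}{v(u-u')}\leq\max\big(|\sigma(w,u)-\sigma(w',u')|,\ |\sigma(w',u')-\sigma(w,u')|\big)\ .
\]
The first difference is $\rho(w)(y-y_0(w))-\rho(w')(y-y_0(w'))$, and $|y|$ is bounded on $U$. So by Lemma \ref{lipschitz} (i), both terms are bounded by a fixed multiple of $\omega(w-w')$. Hence there is a power $q$ of $p$, independent of the points, with
\[
|u-u'|\leq|w-w'|^{1/q}\ .
\]
On a polydisc in the fibre, with normalized coordinates $z$, write $u_j=\sum_af_az^a$. Suppose that the $i$-th entry of $a$ has exact denominator $p^k>q$. Replace $z_i$ by $z_i+\eta$, where $\eta$ is a new variable with $|\eta|\leq\epsilon$. In the resulting difference of values of $u_j$, the coefficient of $z^az_i^{-1/p^k}\eta^{1/p^k}$ is $f_a$ times an element of $\F_p^\times$. Therefore $|f_a|\epsilon^{1/p^k}\leq\epsilon^{1/q}$. Letting $\epsilon\to0$ gives $f_a=0$. Thus $u_j^q$ is a power series in $z$, as desired.
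\end{proof}

\section{Banach--Colmez spaces of large slope}

\subsection{The obstruction}

Let $C$ be of characteristic $p$. The representability of Banach--Colmez spaces themselves is discussed in \cite{LB} and \cite[\S II.2]{FS}. We need a local statement about maps out of them.

\begin{prop}\label{obstruction} Let $\sN\neq0$ be a vector bundle on $X_C$ with all slopes $>1$. Let $\iota\colon\BC(\sN)\to M$ be a map of diamonds over $C$ which is injective on $C$-points. Then $\iota(0)$ has no perfectoid open neighborhood.
\end{prop}

\begin{proof} By \cite[Proposition II.3.1]{FS}, applied to $\sN(-1)$, there is an exact sequence
\[
0\to\OO^m\to\OO(1)^N\to\sN\to0\ .
\]
Identify $\BC(\OO(1))$ with the multiplicative perfectoid disc $|T-1|<1$ by $T\mapsto\log[T]$. Assume that $\iota(0)$ has an affinoid perfectoid neighborhood. For small $\delta\in\gm_C$, the subgroup $\D=\{|T_i-1|\leq|\delta|\}$ of $\BC(\OO(1))^N$ maps into it. This map is not constant, and functions on an affinoid separate $C$-points. So there is a nonconstant function on $\D$ which is invariant under the open subgroup $K=\D(C)\cap\Q_p^m$ of $\Q_p^m$.

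Let $D=C\langle(T-1)/\delta\rangle$, and let $a$ run over $(\Z[\frac1p]\cap[0,1))^N$. Then $\OO(\D)=\widehat\bigoplus_aD\,(T-1)^a$, and the norms of the $(T-1)^a$ lie between $|\delta|^N$ and $1$. The $(T-1)^a$ and the $T^a$ are bases of the same $\F_p$-vector space. Hence also $\OO(\D)=\widehat\bigoplus_aD\,T^a$, and this decomposition is stable under translations. Some component of our function is nonconstant and $K$-invariant. Raising it to a power of $p$, we find a nonconstant $K$-invariant $g\in D$.

The stabilizer of $g$ is a proper closed analytic subgroup of the rigid group $\Spa D$, and it contains $K$. Its completion at the identity is a proper formal subgroup of $\hat{\mathbb G}_m^N$. As $C$ has characteristic $p$, Cartier duality shows that it lies in the kernel of a character $T^e$ with $0\neq e\in\Z_p^N$. So $T^e=1$ on the stabilizer near the identity, hence on an open subgroup of $K$. This means that $e\colon\OO(1)^N\to\OO(1)$ kills $\OO^m$. It thus gives a nonzero map $\sN\to\OO(1)$, which is impossible.
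\end{proof}

\section{Moduli of shtukas at infinite level}

\subsection{Equations, and the tangent bundle}\label{equations}

Let $S$ be affinoid perfectoid of characteristic $p$, with an untilt over $E$ defining a divisor $\infty\subset X_S$, and let $\sE$ be a $G$-bundle on $X_S$. The fibre $M$ of $\mathrm{BL}_\mu$ over $S$ parametrizes the trivializations $\alpha$ of $\sE$ away from $\infty$ which are meromorphic, and of type $\mu'\leq\mu$ at each geometric point. Here type $\mu'$ means that for some $g\in G(B_\dR^+)$ and all representations $V$,
\begin{equation}\label{type}
\alpha(\sE(V)^\wedge_\infty)=g\,\mu'(t)^{-1}(V\otimes B_\dR^+)\ ,
\end{equation}
where $t$ is a uniformizer of $B_\dR^+$. We normalize $\sE_b$ as in \cite{FS}, so that its slopes are the negatives of those of $b$. Then the bundles that occur are the $\sE_b$ with $b\in B(G,\mu^{-1})$, by \cite[Proposition 3.5.3]{CS} and \cite[Corollary 5.4]{Vie}. The slopes of the adjoint bundle $\sE_b(\fg)$ are $0$ and the $\langle\gamma,\nu_b\rangle$.

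\begin{Theorem}\label{sufficient} If every factor of $G_{\mathrm{ad}}$ satisfies (a) or (b) of Theorem B, then $M$ is a perfectoid space.
\end{Theorem}

We fix a full point $x$ of $M$, and have to find a perfectoid neighborhood of it. By Lemma \ref{etaledescent}, we may replace $S$ by any special \'etale space over $S$ through which $x$ factors. In particular, we assume that the untilt lies over a finite Galois extension $E'$ of $\Q_p$ which contains $E$ and splits $G$.

Choose a representation $V$ of $G$ such that $G\to\mathrm{End}(V)$ is a closed immersion, $V$ contains $\fg$, and the highest weights $\chi$ occurring in $V_{E'}$ generate the monoid of dominant weights. Let $\sH$ be the modification of $\sHom(\sE(V),V\otimes\OO)$ at $\infty$ which allows a pole of order $\langle\chi,\mu\rangle$ in the $\chi$-isotypic part $V_\chi$ of the target. A trivialization of type $\mu'$ is a section of $\sH$ if and only if $\langle\chi,\mu'\rangle\leq\langle\chi,\mu\rangle$ for all dominant $\chi$. There are finitely many such $\mu'$, and $\mu'\leq\mu$ holds exactly for those which have the same class as $\mu$ in $\pi_1(G)$. As Schubert varieties are closed, $M$ is open and closed in the space of trivializations that are sections of $\sH$.

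The complement of $\infty$ in the schematic curve is affine. Over it, the scheme $Z$ of trivializations of $\sE$ is smooth, and is a finitely presented closed subscheme of the total space of $\sH$. Generators of its ideal give a polynomial map $P\colon\sH\to\OO(e\infty)^{n'}$ for large $e$. So Theorem \ref{criterion} applies to $M$, and $\sT_x$ is the sheaf of sections of $\sH$ which are tangent to $Z$ away from $\infty$. These are the $\eta\circ\alpha_x$, where $\eta$ is a local section of $\fg\otimes\OO$, meromorphic at $\infty$, such that
\begin{equation}\label{tangent}
\eta\big(\alpha_x(\sE(V_\chi)^\wedge_\infty)\big)\subset t^{-\langle\chi,\mu\rangle}V_\chi\otimes B_\dR^+\qquad\text{for all $\chi$ in $V_{E'}$.}
\end{equation}

The Lie algebra $\fg$ is the sum of its center and of the Lie algebras $\fh$ of the factors $H$. For each factor, let $\pi\colon X_F=X_C\otimes_{\Q_p}F\to X_C$ be the projection, and let $\infty_\tau$ be the points above $\infty$. Closed points of $X_F$ have degree one, and $\pi_*$ divides Harder--Narasimhan slopes by $f$. Put $D_\mu=\sum k_\tau\infty_\tau$, a divisor of degree $k$.

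\begin{lemma}\label{polebound} For $\eta$ as in \eqref{tangent}, the central component has no pole, and the component in $\fh$ is a section of $\pi_*(\fh\otimes_F\OO_{X_F}(D_\mu))$.
\end{lemma}

\begin{proof} Let $\mu'$ be the type of $\alpha_x$. Conjugating $\eta$, we may assume that $g=1$ in \eqref{type}. If $\chi$ is a character of $G$, then $\langle\chi,\mu'\rangle=\langle\chi,\mu\rangle$, so \eqref{tangent} says that $d\chi(\eta)$ has no pole. This gives the first claim.

Next apply \eqref{tangent} to a simple ideal $\fh_\tau\subset\fg_{E'}$. The lattice $\mu'(t)^{-1}(\fh_\tau\otimes B_\dR^+)$ contains a Borel subalgebra $\mathfrak b$ of $\fh_\tau$, so $[\eta,\mathfrak b]\subset t^{-k_\tau}\fh_\tau\otimes B_\dR^+$. As the centralizer of $\mathfrak b$ in $\fh_\tau$ is zero, the $\fh_\tau$-component of $\eta$ has a pole of order at most $k_\tau$.
\end{proof}

The bundle in the lemma is semistable of slope $k/f$. So if all factors satisfy (a), then $\sT_x$ has slopes $\leq1$, and Theorem \ref{sufficient} follows from Theorem \ref{criterion}.

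\subsection{Inner forms of type $A$ and $C$}

Consider a factor that satisfies (b). Write $A\otimes\OO=\sEnd(\sV_0)$, where $\sV_0$ is semistable of rank $n$ and slope $\lambda$; this is possible over $S$ after a finite \'etale base change. Lift $\mu_\tau$ to $\GL_n$, with weights $\mu_{\tau,1}\geq\dots\geq\mu_{\tau,n}$ of sum $|\mu_\tau|$. In both types, $k_\tau=\mu_{\tau,1}-\mu_{\tau,n}$. Replacing $A$ by its opposite algebra exchanges $(\lambda,m_+,m_-)$ with $(1-\lambda,m_-,m_+)$. So we may assume that $\lambda\geq\frac12$, and then $m_+=1$.

We will add equations coming from the standard representation. This representation is only projective, so we pass to a finite cover. Let $\sL_0=(\det\sV_0)(\sum|\mu_\tau|\infty_\tau)$.

\begin{lemma} After a special \'etale base change through which $x$ factors, the $\PGL_n$-bundle on $X_S\otimes F$ induced by $\sE$ comes from a vector bundle $\sV$ with an isomorphism $\delta\colon\det\sV\cong\sL_0$.
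\end{lemma}

\begin{proof} The pairs $(\sV,\delta)$ form a gerbe under the $n$-th roots of unity on the \'etale site of $X_S\otimes F$. Let $\Spa(C_0,C_0^+)=\varprojlim S_i$ be the full point of $S$ below $x$, with $C_0$ the completed algebraic closure of the residue field. Over $C_0$, a lift $\sV$ exists because the curve has trivial Brauer group, \cite{Far}. The existence of $\alpha_x$ shows that $\deg\sV\equiv\deg\sL_0\pmod n$, so after a twist $\delta$ exists as well. \'Etale cohomology commutes with cofiltered limits of spatial diamonds, \cite[Proposition 14.9]{ECD}. Hence the gerbe is trivial over some $S_i$.
\end{proof}

Let $Z'\to Z$ be the finite \'etale cover that parametrizes lifts of $\alpha$ to an isomorphism $\tilde\alpha\colon\sV\to\sV_0$ away from the $\infty_\tau$, with $\det\tilde\alpha=\delta$. We embed it by $\alpha$ and the $\wedge^j\tilde\alpha$ into
\[
\sH\oplus\bigoplus_{j=1}^n\pi_*\sHom(\wedge^j\sV,\wedge^j\sV_0)\Big(\sum_\tau(\mu_{\tau,1}+\dots+\mu_{\tau,j})\infty_\tau\Big)\ .
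\]
Let $M'$ be the space of sections of this bundle that lie in $Z'$ and have $\alpha\in M$.

\begin{lemma} The map $M'\to M$ is a torsor under the group of $n$-th roots of unity in $F$.
\end{lemma}

\begin{proof} The map $\Gr_{\GL_n,\leq\mu_\tau}\to\Gr_{\PGL_n,\leq\mu_\tau}$ is quasicompact, separated and bijective on geometric points, so it is an isomorphism. Hence $\alpha$ determines a modification $\sV'$ of $\sV_0$ bounded by the $\mu_\tau$. It has determinant $\sL_0$ and the same projective bundle as $\sV$. So $\sV'=\sV\otimes\sL$ for a line bundle $\sL$ with a trivialization of $\sL^{\otimes n}$, and the lifts $\tilde\alpha$ are the compatible trivializations of $\sL$. Finally, line bundles of degree zero are equivalent to pro-\'etale $F^\times$-torsors, \cite[Theorem II.2.19]{FS}.
\end{proof}

We carry out this construction simultaneously for all factors of type (b), and lift $x$ to a full point $x'$ of the resulting cover $M'$. As $Z'\to Z$ is \'etale, $\sT_{x'}$ is a subsheaf of $\sT_x$. By Lemma \ref{polebound}, Theorem \ref{criterion} and Lemma \ref{etaledescent}, the following proposition finishes the proof of Theorem \ref{sufficient}.

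\begin{prop} For a factor of type (b), the $\fh$-components of the sections of $\sT_{x'}$ lie in the direct image of a bundle on $X_F$ with all slopes $\leq k-1=f$.
\end{prop}

\begin{proof} Regard the component $\eta$ as a meromorphic endomorphism of $\sV_0$ of trace zero. Fix $\tau$, and write $\mu_i$ for $\mu_{\tau,i}$. Choose a basis $e_i$ of the completion $L$ of $\sV_0$ at $\infty_\tau$, such that the lattice defined by $\tilde\alpha$ is $L'=\bigoplus t^{-\mu'_i}B_\dR^+e_i$, with $\mu'\leq\mu_\tau$ dominant. The new tangent conditions are
\[
\eta(\wedge^jL')\subset t^{-(\mu_1+\dots+\mu_j)}\wedge^jL\ .
\]
Write $\eta=\sum\eta_{il}\,e_i\otimes e_l^*$, and let $o_{il}$ be the pole order of $\eta_{il}$. Put
\[
I_+=\{i\mid\mu'_i=\mu_1\}\ ,\qquad I_-=\{l\mid\mu'_l=\mu_n\}\ .
\]
Their cardinalities are at most the multiplicities of $\mu_1$ and $\mu_n$ in $\mu_\tau$. The conditions for $j=n-1$ and $j=1$ give $o_{il}\leq\mu'_i-\mu_n$ and $o_{il}\leq\mu_1-\mu'_l$. Writing $[\,\cdot\,]$ for the truth value of a statement, we get
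\begin{equation}\label{oneside}
o_{il}\leq k_\tau-1+[i\in I_+]\ ,\qquad o_{il}\leq k_\tau-1+[l\in I_-]\ .
\end{equation}

Suppose that $\mu_2<\mu_1$, $k_\tau\geq2$ and $I_+=\{1\}$. We claim that then
\begin{equation}\label{twosides}
o_{il}\leq k_\tau-2+[i\in I_+]+[l\in I_-]\ .
\end{equation}
By \eqref{oneside}, only the case $i\neq1$, $l\notin I_-$ needs proof. If $l=1$, then $o_{i1}\leq\mu_1-\mu_1'=0$. If $l\neq1$, the coefficient of $e_1\wedge e_i$ in $\eta(e_1\wedge e_l)$ is $\eta_{il}+[i=l]\eta_{11}$, and $\eta_{11}$ has no pole. So the condition for $j=2$ gives $o_{il}\leq\max(0,\mu_2-\mu'_l)\leq k_\tau-2$.

Choose embeddings $\tau_+$ and $\tau_-$ at which the minima $m_+=1$ and $m_-$ are attained. We can arrange that $\tau_+\neq\tau_-$ or $k_{\tau_+}\geq2$. Indeed, if $\tau_+=\tau_-$ and $k_{\tau_+}=1$, then $m_-=n-1$. As $k\geq2$, there is another $\tau$ with $k_\tau>0$, and it also attains $m_-$.

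If $\tau_+=\tau_-$ and $I_+$ is empty there, then by \eqref{oneside} $\eta$ is a section of $\sEnd(\sV_0)(D_\mu-\infty_{\tau_+})$, which is semistable of slope $k-1$. Otherwise, let $\sV_+\supset\sV_0$ be obtained by adjoining the $t^{-1}e_i$, $i\in I_+$, at $\infty_{\tau_+}$. Let $\sV_-\supset\sV_0^\vee$ be obtained by adjoining the $t^{-1}e_l^*$, $l\in I_-$, at $\infty_{\tau_-}$. By \eqref{oneside} and \eqref{twosides}, $\eta$ is a section of
\[
\sV_+\otimes\sV_-\otimes\OO(D_\mu-\infty_{\tau_+}-\infty_{\tau_-})\ .
\]
A subbundle of $\sV_+$ of rank $r$ has degree at most $\lfloor r\lambda\rfloor+\min(r,m_+)$, and this is $\leq r$ because $m_+\lambda<1$. So the slopes of $\sV_+$ are $\leq1$. In the same way, $m_-(1-\lambda)<1$ shows that the slopes of $\sV_-(1)$ are $\leq1$. Hence the displayed bundle has slopes at most $1+0+(k-2)$.
\end{proof}

\subsection{The converse}

\begin{prop}\label{nowhere} If $\langle\gamma,\nu_b\rangle>1$ for some root $\gamma$, then no nonempty open subspace of $\M_{b,\mu,\mathbb{C}_p}$ is perfectoid.
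\end{prop}

\begin{proof} Perfectoid spaces are stable under extension of the base field. So we may assume that the open subspace contains a point $\alpha$ that is rational over an algebraically closed base field $C$. Let $\sN\subset\sE_b(\fg)$ be the Harder--Narasimhan piece of largest slope; this slope is $>1$. Its sections raise slopes in every representation, so they are nilpotent. Then $\eta\mapsto\alpha\circ\exp(\eta)$ is an injective map from $\BC(\sN)$ to the moduli space, and Proposition \ref{obstruction} applies.
\end{proof}

\begin{prop}\label{largeslope} If some factor of $G_{\mathrm{ad}}$ satisfies neither (a) nor (b), then there is a modification $\sE$ of type $\mu$ of the trivial $G$-bundle such that $\sE(\fg)$ has a slope $>1$.
\end{prop}

\begin{proof} We have $k>f$. Call a nonzero subbundle $\sN\subset\fh\otimes\OO_{X_F}$ {\em extremal} if for each $\tau$, some conjugate of $\mu_\tau$ over $B_\dR^+$ acts with weight $k_\tau$ on the completion of $\sN$ at $\infty_\tau$. If we modify by these conjugates, then $\sE(\fg)$ contains $\pi_*\sN(D_\mu)$. So we need an extremal subbundle of slope $>f-k$.

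Suppose that $H$ is not a non-split inner form of type $A$ or $C$. In the list of Tits indices over $p$-adic fields, \cite[Table II]{Tits}, the simple roots that are not orthogonal to $\theta$ are then always distinguished. These are the two end vertices in type $A$, the first vertex in split type $C$, the second vertex in types $B_n$ ($n\geq3$) and $D_n$ ($n\geq 4$), and the vertex of the adjoint representation in the exceptional types. So the stabilizer of a highest root line in $\fh$ has a conjugate defined over $F$. The corresponding line gives an extremal $\sN\cong\OO$.

Let $H$ be a non-split inner form of type $A$. Take a subbundle $\sV_1\subset\sV_0$ of rank $\leq m_+$, and a line bundle quotient $\sV_2$ of $\sV_0/\sV_1$. Then $\sN=\sHom(\sV_2,\sV_1)$ is extremal. If
\begin{equation}\label{room}
\rk\sV_1-\deg\sV_1\leq n(1-\lambda)\ ,
\end{equation}
then $\sV_0/\sV_1$ has slope $\leq1$. So it has a nonzero map to $\OO(1)$, and we can choose $\sV_2$ of degree $\leq1$. Note that $n\lambda$ and $n(1-\lambda)$ are positive integers.

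First let $\sV_1$ be the saturation of a nonzero section of $\sV_0$. It has degree $0$, so \eqref{room} holds and $\sN$ has slope $\geq-1$. This settles the case $k\geq f+2$. If $k=f+1$, then (b) fails, so by duality we may assume that $m_+\geq r:=\lceil1/\lambda\rceil$. Let $\sV_1$ be the saturation of the image of a nonzero map $\OO(1/r)\to\sV_0$. It has rank $\leq r$ and degree $\geq1$. Since $n(1-\lambda)\geq1/\lambda-1>r-2$, condition \eqref{room} holds, and $\sN$ has slope $>-1$.

Finally, let $H$ be non-split of type $C$ and of absolute rank $\geq2$. Then $\fh\otimes\OO\cong(\Sym^2\sV_0)(-1)$. The square of a line subbundle of degree $0$ of $\sV_0$ gives an extremal $\sN$ of degree $-1$, which settles $k\geq f+2$. If $k=f+1$, then $m_+\geq2$. The second vertex is distinguished in the Tits index of $H$, so the stabilizer of some isotropic plane is defined over $F$. The center of its unipotent radical gives an extremal $\sN\cong\OO^3$.
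\end{proof}

\begin{proof}[Proof of Theorems A and B] The condition of Theorem B implies (i) by Theorem \ref{sufficient}, and (i) clearly implies (ii). Proposition \ref{nowhere} is the last assertion of Theorem A. Since the fibres in (ii) are nonempty, it also shows that (ii) implies (iii). By Proposition \ref{largeslope}, (iii) implies the condition of Theorem B.
\end{proof}

\subsection{A single fibre}

The following example shows that the question for one fixed $b$ has a different answer.

\begin{prop}\label{single} Let $G=\GL_n$ over $\Q_p$, and let $\mu=(\mu_1\geq\dots\geq\mu_n)$ with $\sum\mu_i=0$. Then $\M_{1,\mu,\mathbb{C}_p}$ is perfectoid if and only if $\mu_1\leq1$ or $\mu_n\geq-1$.
\end{prop}

\begin{proof} Let $V$ in \S\ref{equations} contain the standard representation and its dual. Then $\sT_x$ injects into $\OO(\mu_1)^{n^2}$ and into $\OO(-\mu_n)^{n^2}$. So the condition is sufficient by Theorem \ref{criterion}.

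If $\mu_1\geq2$ and $\mu_n\leq-2$, then by concavity all proper partial sums of $\mu$ are $\geq2$, so that $\mu\geq(2,0,\ldots,0,-2)$. The elementary matrices $1+yE_{12}$ with $y\in H^0(\OO(2\infty))$ then give an injection $\BC(\OO(2))\to\M_{1,\mu,\mathbb{C}_p}$, and we conclude by Proposition \ref{obstruction}.
\end{proof}

\end{document}
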